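\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{amsthm}

\newcommand{\Tr}{{\rm Tr}}
\newcommand{\val}{{\rm val}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}

\begin{document}
\title{Amplifications and embeddings into ultrapowers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\omega$ be a free ultrafilter on $\mathbb{N}$. We construct a separable $II_1$ factor $M$ which embeds in the ultrapower of its amplification $M^t$ only when $t$ is an integer. In particular $M \otimes M_2(\C)$ does not embed in $M^{\omega}$, and no two amplifications of $M$ have the same universal theory. The main tool is that central sequences for a property (T) group survive an unbounded number of basic constructions.
\end{abstract}

\section{Introduction}

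The universal theory of a $II_1$ factor $M$ was studied in \cite{FHS}. It records which separable algebras embed in $M^{\omega}$. A positive answer to Connes' embedding problem would have meant that there is only one such theory. The answer is negative \cite{JNVWY}, and Goldbring and Hart \cite{GH} deduced that there are infinitely many.

This leaves open which algebras built from $M$ must embed in $M^{\omega}$. The free product of $M$ with the hyperfinite factor always does, by Popa \cite{PoF}. The first question for tensor products is whether $M \otimes M_2(\C)$ always embeds in $M^{\omega}$, or equivalently whether the universal theory is invariant under amplification. We will answer this negatively. Theorem 3 gives a factor $M$ with
$$\{t>0 : M \mbox{ embeds in } (M^t)^{\omega}\} = \{1,2,3,\dots\},$$
which is the smallest set possible.

Two weaker forms of this rigidity are known. Popa and Vaes \cite{PV} found factors which embed in $M^t$ itself only for integer $t$. Very recently Ando and Goldbring \cite{AG} showed that a matrix ultraproduct is not elementarily equivalent to any nontrivial amplification of itself, and Alekseev and Thom \cite{AT} proved this for an explicit family. These last examples are Connes embeddable, so all of their amplifications have the same universal theory.

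In our problem nothing is known about the embedding, and its relative commutant may be very large. Our argument resembles in part the one used by Burstein \cite{Bu} for central sequences of commuting-square subfactors. There an element is moved along a tower of basic constructions, further at each coordinate of the ultrapower. A Perron-Frobenius estimate, uniform in the number of steps, keeps it from vanishing in the limit. Commuting squares then reduce the required inequality to a single coordinate.

In section 3 we prove a uniform estimate of this kind for towers of bimodules, with property (T) in place of Perron-Frobenius theory. Combined with the deformation of \cite{IPP}, it locates suitable property (T) subalgebras in the ultrapower of an amalgamated free product. Peterson \cite{Pe} has used deformations and property (T) in ultraproducts to study elementary equivalence. The idea of improving an approximate action of a property (T) group by discarding a small set comes from Kun \cite{Ku}.

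In section 4 we glue three factors along a triangle of commuting squares. Any embedding must send each of the three into a conjugate of its own ultrapower, and the triangle can only close when $t$ is an integer. The three factors are chosen using the theorems ${\rm MIP}^*={\rm RE}$ \cite{JNVWY} and ${\rm MIP}^{co}={\rm coRE}$ \cite{Li}, so $M$ is not explicit. Some input of this strength is needed, since the conclusion refutes Connes embeddability.

We fix $\omega$ once and for all, and take limits in $k$ along it.

\section{Coarse subfactors}

\subsection{Bimodules and bounded sequences}

Our algebras carry faithful normal tracial states $\tau$, unless they are called semifinite. An $M$-$N$ bimodule is \emph{coarse} if it embeds in a multiple of $L^2M \otimes L^2N$. This property passes to direct sums, to restrictions, and to relative tensor products with arbitrary bimodules.

A subalgebra $Q \subset M$ is \emph{coarse} if $L^2M \ominus L^2Q$ is a coarse $Q$-$Q$ bimodule (cf.\ \cite{PoC}). This relation is transitive, and is preserved by matrix amplification and by cutting with a projection of $Q$. An algebra with a coarse $II_1$ subfactor is a factor.

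Let $M = M_1 *_E M_2$ and $H_i = L^2M_i \ominus L^2E$. With tensor products over $E$, grouping reduced words gives
\begin{align}
L^2M &= \bigoplus_{r \ge 0} L^2M_1 \otimes (H_2 \otimes H_1)^{\otimes r} \otimes L^2M_2, \label{w1}\\
L^2M \ominus L^2M_1 &= \bigoplus_{r \ge 0} L^2M_1 \otimes H_2 \otimes (H_1 \otimes H_2)^{\otimes r} \otimes L^2M_1. \label{w2}
\end{align}

\begin{lem}
Let $E$ be coarse in $M_2$, for instance $E=\C$. Then $M_1$ is coarse in $M = M_1 *_E M_2$, and the $M_1$-$M_2$ bimodule $L^2M$ is the sum of $L^2M_1 \otimes_E L^2M_2$ and a coarse bimodule.
\end{lem}
\begin{proof}
Every term of (\ref{w1}) or (\ref{w2}) which involves $H_2$ is coarse.
\end{proof}

A sequence $\xi=(\xi_k)$ of vectors in $M$-$N$ bimodules is \emph{left bounded} if $\|x\xi_k\| \le c\|x\|_2$ for some $c$ and all $k$ and $x \in M$. It is \emph{bounded} if the same holds on the right as well. We regard $\xi$ as a vector of the Hilbert space ultraproduct. The algebra $M^{\omega}$ acts normally on left bounded sequences.

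Suppose that the left action of $M$ on $H$ extends to a normal action of a semifinite algebra $(\mathcal{N},\Tr)$, still commuting with $N$. For $\xi \in H$, define the \emph{modulus} $h \in L^2(\mathcal{N})_+$ by $\Tr(yh^2) = \ip{y\xi}{\xi}$. For $x \in M$ and unitaries $u \in M$, $u' \in N$, the Powers-St{\o}rmer inequality gives
\begin{equation}\label{mod}
\|xh\|_2 = \|hx^*\|_2 = \|x\xi\|, \qquad \|uh-hu\|_2^2 \le 2\|\xi\|\,\|u\xi - \xi u'\|.
\end{equation}

Let $Q \subset M$, and let $X \subset pM^{\omega}p$ be a von Neumann subalgebra with unit $p \neq 0$. We say that $X$ \emph{approaches} $Q$ if there is a nonzero bounded sequence $h=ph$ in $L^2\langle M,e_Q\rangle_+$ which commutes with $X$.

\begin{lem}
Let $\xi = p\xi$ be a nonzero left bounded sequence in $M$-$N$ bimodules $L^2M \otimes_Q K_k$. Suppose that $X$ is generated by unitaries $x$, each satisfying $x\xi = (\xi_k y_k)$ for some unitaries $y_k \in N$. Then $X$ approaches $Q$. The same holds with left and right exchanged.
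\end{lem}
\begin{proof}
The algebra $\langle M,e_Q\rangle$ acts on $L^2M \otimes_Q K_k$. Let $h_k$ be the modulus of $\xi_k$, and apply (\ref{mod}) to unitary lifts of $x+1-p$.
\end{proof}

A coarse bimodule embeds in one of the form $L^2M \otimes_Q K$, for any $Q$.

\subsection{Games and large subalgebras}

A \emph{game} $G$ consists of finite sets of questions and answers, a rational probability distribution $\mu$ on pairs of questions, and a set of winning tuples $(x,y,a,b)$. A \emph{strategy} in a tracial algebra assigns to each question $x$ a partition of unity by projections $\{e^x_a\}_a$. Its \emph{score} is the sum of $\mu(x,y)\tau(e^x_ae^y_b)$ over the winning tuples. It is \emph{perfect} if the score is $1$, that is, if $e^x_ae^y_b=0$ for all losing tuples with $\mu(x,y)>0$.

For a finite factor $Q$, let $\val(G,Q)$ be the supremum of the scores of strategies in all algebras $qM_n(Q)q$.

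\begin{lem}
Let $Q \subset M$ be a factor. If $X$ approaches $Q$ and contains a perfect strategy for $G$, then $\val(G,Q)=1$.
\end{lem}
\begin{proof}
Lift each $e^x_a$ to a sequence of projections, and let $f_{\lambda}$ be the spectral projection of $h_k^2$ for $(\lambda,\infty)$. Then $\int_0^{\infty}\|yf_{\lambda}\|_2^2\,d\lambda = \|yh_k\|_2^2$. From \cite{Co}, for $u$ unitary,
$$\int_0^{\infty}\|[u,f_{\lambda}]\|_2^2\,d\lambda \le 2\|h_k\|_2\|[u,h_k]\|_2.$$
Take $u = 1-2e^x_a$, and for $y$ take the losing products and the elements $1-\sum_a e^x_a$. We obtain nonzero finite projections $f_k$ such that all $\|[u,f_k]\|_2$ and $\|yf_k\|_2$ are $o(\|f_k\|_2)$.

The compressions of the $e^x_a$ thus form a perfect strategy in the tracial ultraproduct of the algebras $f_k\langle M,e_Q\rangle f_k$. These are amplifications of $Q$, and partitions of unity lift.
\end{proof}

Call $X$ \emph{large} if it contains a perfect strategy for a game $G$ with $\val(G,\C)<1$. Nonzero homomorphic images of large algebras are large. By Lemma 3, a large algebra does not approach $\C$.

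\begin{lem}
Let $Q \subset M$ be coarse, $X \subset qQ^{\omega}q$ large, and $\psi:X \to Q^{\omega}$ a $^*$-homomorphism. If $w \in qM^{\omega}$ satisfies $xw=w\psi(x)$ for all $x \in X$, then $w \in Q^{\omega}$. In particular $X' \cap qM^{\omega}q \subset Q^{\omega}$.
\end{lem}
\begin{proof}
The element $w-E_{Q^{\omega}}(w)$ satisfies the same relation. It is a bounded sequence in the coarse bimodule $L^2M \ominus L^2Q$. If it were nonzero, Lemma 2 applied inside $Q$ would show that $X$ approaches $\C$.
\end{proof}

A nonzero partial isometry $v \in M^{\omega}$ \emph{carries $X$ into $Q^{\omega}$} if $vv^* \in X' \cap pM^{\omega}p$ and $v^*Xv \subset Q^{\omega}$. We call $v$ \emph{full} if $vv^*=p$.

\begin{lem}
Let $Q \subset M$ be a coarse $II_1$ subfactor, and $X \subset pM^{\omega}p$ large. If $X$ approaches $Q$, then $X$ can be carried into $Q^{\omega}$. If $Xr$ can be carried into $Q^{\omega}$ for every nonzero projection $r \in X' \cap pM^{\omega}p$, then a full partial isometry carries $X$ into $Q^{\omega}$.
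\end{lem}
\begin{proof}
Write $e=e_Q$ and $H = L^2\langle M,e\rangle = L^2M \otimes_Q L^2M$. Take $h$ as in the definition, with $\|h_k\|_2=1$ and bound $c \ge 1$.

We have $H \otimes_M H = L^2M \otimes_Q L^2M \otimes_Q L^2M$. Splitting the middle factor writes this as the sum of $H$ and a coarse bimodule. The projection onto $H$ is multiplication of operators. Since $\|h_k \otimes \eta\| \le c\|\eta\|_2$, it follows that $\|h_k\| \le c$.

The sequence $(h_k \otimes h_k)$ is bounded and commutes with $X$. Its coarse component vanishes by Lemmas 2 and 3. Define $z_k \in M_+$ by $\tau(xz_k) = \Tr(xh_k^2)$. Then $\tau(z_k)=1$, so
$$\lim \Tr(h_k^4) = \lim \|h_k \otimes h_k\|^2 = \lim \tau(z_k^2) \ge 1.$$
Let $f_k$ be the spectral projection of $h_k^2$ for $[\frac12,\infty)$. Since $\Tr(h_k^4) \le \frac12 + c^4\Tr(f_k)$, we get $\lim \Tr(f_k) \ge 1/(2c^4)$.

Fix a projection $q \in Q$ of trace $1/(3c^4)$. As $\langle M,e\rangle$ is a factor, it contains partial isometries $V_k$ with $V_k^*V_k = qe$ and $V_kV_k^* \le f_k \le 2h_k^2$. Write $V_k = a_ke$ with $a_k \in L^2M$. For $x \in M$,
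$$\|xa_k\|_2 = \|xV_k\|_2 \le \sqrt2\,\|xh_k\|_2 \le \sqrt2\,c\|x\|_2.$$
So $(a_k)$ defines an element of $M^{\omega}$. Also $\Tr(h_ka_kea_k^*) \ge \tau(q)/\sqrt2$.

Therefore $h$ is not orthogonal to the closed span of $M^{\omega}eM^{\omega}$. Because $E_{Q^{\omega}}$ acts coordinatewise, this span is the bimodule $L^2\langle M^{\omega},e_{Q^{\omega}}\rangle$. Projecting $h$ onto it gives a nonzero $X$-central vector supported under $p$.

Popa's intertwining theorem \cite{PoI} now provides a $^*$-homomorphism $\psi: X \to M_n(Q^{\omega})$ and a nonzero partial isometry $v \in pM_{1,n}(M^{\omega})$ with $xv = v\psi(x)$. By Lemma 4, $v^*v \in M_n(Q^{\omega})$. Its unnormalized trace is at most $1$, so a partial isometry over $Q^{\omega}$ moves it into the first corner. This proves the first statement.

For the second, take a maximal family of partial isometries carrying $X$ into $Q^{\omega}$, with orthogonal left supports. These supports add up to $p$. Since $Q^{\omega}$ is a $II_1$ factor, we may make the right supports orthogonal too, and then take the sum.
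\end{proof}

\section{Towers of bimodules}

\subsection{Central sequences along the tower}

If $H$ is an $M$-$M$ bimodule, then $H \otimes_M \overline{H} = L^2(\mathcal{N})$, where $\mathcal{N}$ is the commutant of the right action. This is the basic construction for $H$. By (\ref{mod}), central sequences pass to it. The error may grow at each step, so nothing follows directly when the number of steps depends on $k$. Property (T) allows us to correct the error as we go.

\begin{thm}
Let $\Gamma$ be a property (T) group, $M$ a $II_1$ factor, and $\pi: \Gamma \to U(M^{\omega})$ a homomorphism. Let $H_{k,j}$, $j \ge 0$, be $M$-$M$ bimodules with $H_{k,j} \otimes_M \overline{H_{k,j}} \subset H_{k,j+1}$. Suppose there is a $\pi(\Gamma)$-central sequence $\zeta_k \in H_{k,0}$ with $\ip{x\zeta_k}{\zeta_k} = \ip{\zeta_k x}{\zeta_k} = \tau(x)$ for $x \in M$. Then for any integers $j_k \ge 0$, there is a nonzero bounded $\pi(\Gamma)$-central sequence in the bimodules $H_{k,j_k} \otimes \ell^2$.
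\end{thm}
\begin{proof}
Let $\Sigma$ be a finite generating set, and lift each $\pi(s)$, $s \in \Sigma$, to unitaries $u_{s,k}$. We omit the index $k$, and identify words in $\Sigma$ with the corresponding products of the $u_s$. On any $M$-$M$ bimodule put
$$\Delta\xi = \frac{1}{4|\Sigma|}\sum_{s \in \Sigma}(2\xi - u_s\xi u_s^* - u_s^*\xi u_s), \qquad \Phi = 1-\Delta.$$
Then $0 \le \Delta \le 1$, and $\Phi^n$ is a convex combination of conjugations by words of length at most $n$. On $M$ itself, $\Phi$ is unital, positive and symmetric for $\tau$.

\medskip\noindent{\it Clean sequences.}
Choose $n=n_k \to \infty$ so slowly that $\|[u_s,\zeta]\| \le e^{-n}$ and $\tau(y) \le e^{-3n}$. Here $y$ is the sum of $|w-1|^2$ over the words $w$ of length at most $n^2$ which are trivial in $\Gamma$. Let $b$ be the spectral projection of $y$ for $(e^{-2n},\infty)$. Then $\tau(b) \to 0$, and for these words both $(w-1)(1-b)$ and $(1-b)(w-1)$ have norm at most $e^{-n}$.

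Call a sequence \emph{negligible} if its norm is $o(n^{-r})$ for every $r$. Fix any sequence $H=(H_k)$ of bimodules. A norm-bounded sequence $\xi$ in $H$ is \emph{clean} if, for every $r$, the maximum of $\|w\xi-\xi\| + \|\xi w-\xi\|$ over trivial words of length at most $rn$ is negligible. This holds when $b\xi=\xi b=0$. Conjugates of trivial words are trivial, so if $\xi$ is clean then so are the $\Phi^i\xi$, uniformly for $i \le n$.

Let $\mathcal{K}$ be the space of clean sequences $\eta$ for which every $[u_s,\eta]$ is negligible. We claim that
\begin{equation}\label{clean}
\Phi^n\xi \in \mathcal{K} \quad\mbox{for every clean } \xi.
\end{equation}
From \cite{Oz}, there is $0<\kappa<1$ such that $\Delta^2-\kappa\Delta$ is a finite sum of hermitian squares in $\mathbb{R}[\Gamma]$. In the free group algebra this identity holds up to a fixed linear combination of terms $v(w-1)$, with $w$ trivial. Put $\xi_i = \Phi^i\xi$ and $\epsilon_i = \ip{\Delta\xi_i}{\xi_i}$. Then for $i<n$,
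$$\epsilon_{i+1} \le \ip{(\Delta-\Delta^2)\xi_i}{\xi_i} \le (1-\kappa)\epsilon_i + \delta,$$
with $\delta$ negligible and independent of $i$. So $\epsilon_n$ is negligible, which proves (\ref{clean}).

For $\eta \in \mathcal{K}$ and $x \in \ell^{\infty}(M)$, both $\Phi^n\eta-\eta$ and $\Phi^n(x\eta)-\Phi^n(x)\eta$ are negligible. Hence
\begin{equation}\label{inv}
\ip{\Phi^n(x)\eta}{\eta} = \ip{x\eta}{\eta}
\end{equation}
for all $\eta$ in the closure $\overline{\mathcal{K}}$ of $\mathcal{K}$ in the Hilbert space ultraproduct.

\medskip\noindent{\it A spectral gap.}
Let $b' \ge b$ be any sequence of projections with $\tau(b') \to 0$. Put $a=10^{-4}$. Choose a $C^1$ function $W$ on $[0,1]$ with
$$W(0)=0, \qquad |W'| \le 10, \qquad W(x) \ge ax, \qquad W' = -1 \mbox{ on } [a,7a].$$
(It rises above $8a$ on $[0,a]$, and stays above $a$ afterwards.)

For each $k$, consider $J(g) = \tau(W(\Phi^n(g)))$ on the set $\{g \in M : b' \le g \le 1\}$, which is complete for $\|\cdot\|_1$. Ekeland's principle \cite{Ek} gives $g$ with $J(g) \le J(b')$ and $J(g') \ge J(g) - \frac1n\|g'-g\|_1$ for all $g'$ in this set. Put $f=1-g$ and $z=\Phi^n(g)$. None of these depend on $H$. We have $a\tau(g) \le J(g) \le 10\tau(b')$, so $\tau(g) \to 0$.

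Take $g' = g+\lambda f^{1/2}qf^{1/2}$, with $q$ any projection, and differentiate at $\lambda=0$. This gives the operator inequality
\begin{equation}\label{ek}
f^{1/2}\,\Phi^n(W'(z))\,f^{1/2} \ge -1/n.
\end{equation}

If $\eta \in \mathcal{K}$ then $f\eta$ is clean, because $f \le 1-b$. Up to a negligible term $z\eta = \eta - \Phi^n(f\eta)$. So by (\ref{clean}), left multiplication by $z$ preserves $\overline{\mathcal{K}}$.

Suppose $\eta \in \overline{\mathcal{K}}$ is a unit vector in the spectral subspace of $z$ for $[a,7a]$. By (\ref{inv}),
$$\|\eta-f^{1/2}\eta\|^2 \le \ip{g\eta}{\eta} = \ip{z\eta}{\eta} \le 7a.$$
Then (\ref{ek}) and (\ref{inv}) give
$$0 \le \ip{W'(z)\eta}{\eta} + 20\sqrt{7a} = -1+20\sqrt{7a} < 0.$$
So this spectral subspace is zero.

\medskip\noindent{\it Moving up the tower.}
Put $F\xi = f^{1/2}\xi f^{1/2}$, and let $m(H_k)$ be the norm of $\Phi^nF$ on $H_k$. If $\eta$ is a unit vector with every $[u_s,\eta]$ negligible, then
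\begin{equation}\label{low}
\lim m(H_k) \ge \ip{F\eta}{\eta} \ge 1-\ip{g\eta}{\eta}-\ip{\eta g}{\eta}.
\end{equation}
In particular $\lim m(H_{k,0})=1$.

Suppose that $m_0 = \lim m(H_k) \ge 1-3a$. Choose unit vectors $\xi$ such that $\eta_0 = \Phi^nF\xi$ has norm $m_0$. By (\ref{clean}), $\eta_0 \in \mathcal{K}$, so
$$m_0^2 = \ip{\xi}{F\Phi^n\eta_0} \le \|F\eta_0\| \le \|f^{1/2}\eta_0\|.$$
The unit vector $\eta_1=\eta_0/m_0$ therefore has $\ip{z\eta_1}{\eta_1} = \ip{g\eta_1}{\eta_1} \le 1-m_0^2 \le 6a$. In view of the gap, the spectral subspace of $z$ for $[0,a)$ is nonzero. By density, some unit vector $\eta \in \mathcal{K}$ has $\ip{g\eta}{\eta}<a$. Applying (\ref{mod}) and (\ref{low}) to the modulus of $\eta$, we conclude that
$$\lim m(H_k \otimes_M \overline{H_k}) \ge 1-2a.$$

It follows that for $\omega$-almost every $k$, we have $m(H_{k,j}) \ge 1-3a$ for \emph{all} $j$. Otherwise we could apply the last paragraph with $H_k$ the bimodule just before the first failure.

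\medskip\noindent{\it Boundedness.}
Now let $H_k = H_{k,j_k}$. For $\xi \in H_k$, let $d(\xi) \in L^1M_+$ be the density of $x \mapsto \ip{x\xi}{\xi}+\ip{\xi x}{\xi}$. For each $k$ take a maximal family of nonzero vectors $\xi^i$ with
$$b\xi^i=\xi^ib=0, \qquad \|\Phi^n\xi^i\| \ge \tfrac12\|\xi^i\|, \qquad d := \sum_i d(\xi^i) \le 1.$$

Suppose that $\tau(d) \to 0$. Apply the above with $b' = b \vee 1_{(1/2,1]}(d)$. For almost every $k$, the range of $F$ contains a vector $\xi$ with $\|\Phi^n\xi\| > \frac12\|\xi\|$, and $b'\xi=\xi b'=0$. Vectors with bounded density are dense in $(1-b')H_k(1-b')$. After perturbing and scaling, we may assume $d(\xi) \le \frac12(1-b')$. Then $d+d(\xi) \le 1$, contradicting maximality.

So $\Xi = \bigoplus_i \xi^i$ is a nonzero sequence in $H_k \otimes \ell^2$. It is bounded and clean. Then $\Phi^n\Xi$ is bounded, has norm at least $\frac12\|\Xi\|$, and is central by (\ref{clean}).
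\end{proof}

\subsection{The tower of an amalgamated free product}

Let $M = M_1 *_E M_2$. For a tracial algebra $C$, put $M_C = M *_E (E \otimes C)$. As in \cite{IPP}, a unitary $w \in C$ defines an automorphism $\alpha_w$ of $M_C$ which fixes $M_1$ and $C$, and equals ${\rm Ad}\,w$ on $M_2$. Let $H(w)$ be $L^2M_C$ with the $M$-$M$ action $x \cdot \xi \cdot y = \alpha_w(x)\xi y$.

\begin{lem}
If $w' \in C'$ is a free copy of $w \in C$, then $H(w) \otimes_M \overline{H(w)} \subset H(ww'^*)$. If $v \in C$ is a Haar unitary, then $H(v)$ is a direct sum of bimodules of the form $K \otimes_{M_i} L^2M$, $i=1,2$.
\end{lem}
\begin{proof}
Multiplication embeds $L^2M_C \otimes_M L^2M_{C'}$ in $L^2M_{C*C'}$. Here $M$ acts by $\alpha_w$ on the left and by $\alpha_{w'}$ on the right. Applying $\alpha_{w'}^{-1}$ gives the first statement.

For the second, note that any $K \otimes_E L^2M$ has the required form. Let $Z = \{v\}''$, so that $M_C = M_Z *_{E \otimes Z} (E \otimes C)$. By (\ref{w2}) and then (\ref{w1}),
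$$L^2M_C \ominus L^2M_Z = K \otimes_{E \otimes Z} L^2M_Z = K' \otimes_E L^2M.$$
We may therefore assume $C=Z$.

For a string $i_1 \dots i_{2n}$ of zeros and ones, consider the words
$$a_0v^{i_1}a_1v^{-i_2}a_2v^{i_3} \cdots v^{-i_{2n}}a_{2n}.$$
Here $a_r \in M_1$ for $r$ even, $a_r \in M_2$ for $r$ odd, and $a_r \perp E$ whenever $0<r<2n$ and $i_r=i_{r+1}$. These words span a dense $^*$-subalgebra of $M_Z$.

For $n \ge 1$ such a word is orthogonal to $M_1$. To see this, split each $a_r$ along $E$. Powers of $v$ then merge only along alternating runs of indices, where they give a nonzero power. What remains is a reduced word in $M_1$, $M_2$ and $E \otimes Z$, with a letter outside $M_1$.

Computing inner products from the middle outwards, we find that different strings give orthogonal subspaces. Each subspace is the tensor product over $E$ of the spaces $L^2M_i$ or $L^2M_i \ominus L^2E$ in which the $a_r$ lie.

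Write each string as $1^r\sigma 0^s$, where $\sigma$ is empty, or begins with $0$ and ends with $1$. Collect the subspaces with the same $\sigma$ and the same parity of $r$. By (\ref{w1}) and (\ref{w2}), the initial segments add up to a copy of $L^2(\alpha_v(M))$, and the final segments to a copy of $L^2M$.

For empty $\sigma$ we obtain the closed spans of $\alpha_v(M)M$ and $\alpha_v(M)vM$. These are $L^2M \otimes_{M_1} L^2M$ and $L^2M \otimes_{M_2} L^2M$. Every other $\sigma$ gives bimodules $L^2M \otimes_E K \otimes_E L^2M$.
\end{proof}

\begin{thm}
Let $M = M_1 *_E M_2$, where $E$ is a $II_1$ factor which is coarse in $M_1$ and $M_2$. Let $X \subset pM^{\omega}p$ be large, and generated by a representation of a property (T) group. Then $X$ can be carried into $M_1^{\omega}$ or into $M_2^{\omega}$.
\end{thm}
\begin{proof}
After a unitary conjugation $p \in E$. Since $pMp = pM_1p *_{pEp} pM_2p$, we may take $p=1$. By Kaplansky density, lift the generators to unitaries $u_{s,k}$ in the $C^*$-algebra generated by $M_1$ and $M_2$. For fixed $k$, the map $w \mapsto \alpha_w(u_{s,k})$ is then uniformly norm continuous, independently of $C$.

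Fix $k$. Choose a nonscalar unitary $w_0 \in C_0 = L^{\infty}[0,1]$ with $\|\alpha_{w_0}(u_{s,k})-u_{s,k}\| \le 1/k$ for all $s$. Put $C_{j+1} = C_j * C_j'$ and $w_{j+1} = w_jw_j'^*$.

Since $\tau(w_{j+1}) = |\tau(w_j)|^2$, these traces go to zero as $j \to \infty$. By freeness, so does $\tau(w_{j+1}^r)$ for each $r \neq 0$. The distribution of $w_j$ thus converges to Haar measure, and the quantile functions of its argument converge uniformly. Working in a masa of $C_j$ containing $w_j$, we find Haar unitaries $v_j$ with $\|w_j-v_j\| \to 0$. Choose $j=j_k$ with $\|\alpha_{w_j}(u_{s,k}) - \alpha_{v_j}(u_{s,k})\| \le 1/k$ for all $s$.

By Lemma 6, Theorem 1 applies to $H_{k,j} = H(w_j)$ and $\zeta_k=1$. Regard the resulting vectors as elements of $H(v_{j_k}) \otimes \ell^2$. They are still right bounded, and still asymptotically commute with the $u_{s,k}$. By Lemmas 6 and 2, $X$ approaches $M_1$ or $M_2$. Both are coarse in $M$, so Lemma 5 finishes the proof.
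\end{proof}

\section{Commuting squares and embeddings}

\subsection{Three incomparable factors}

We first attach a large algebra to a given factor by a chain of commutation relations. This is a variant of the construction in \cite{CIKE}.

Let $S$ be a tracial algebra, and $D$ a $II_1$ factor generated by unitaries $d_1,d_2,\dots$. Let $Q_0 = D * S * L(\mathbb{F}_{\infty})$, with $x_1,x_2,\dots$ the free generators, and put
$$L_1 = (S \cup \{x_r\}_r)'', \qquad L_2 = (S \cup \{d_rx_r\}_r)''.$$
The $d_rx_r$ are again free Haar unitaries, free from $D*S$. So $Q_0 = D*L_1 = D*L_2$. With two further copies $S^{(1)}$, $S^{(2)}$ of $S$, define
$$Q_1 = Q_0 *_{L_1} (L_1 \otimes S^{(1)}), \qquad P(S,D) = Q_1 *_{L_2} (L_2 \otimes S^{(2)}).$$

\begin{lem}
$D$ is coarse in $P=P(S,D)$, so $P$ is a factor. Suppose that $S$ is large, $Q \subset M$ is coarse, and $\pi:P \to qM^{\omega}q$ is an embedding with $\pi(S) \subset Q^{\omega}$. Then $\pi(P) \subset Q^{\omega}$.
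\end{lem}
\begin{proof}
By Lemma 1, $D$ is coarse in $Q_0$, and $L^2Q_0$ is a coarse $D$-$L_i$ bimodule. By (\ref{w2}), $L^2Q_1 \ominus L^2Q_0 = L^2Q_0 \otimes_{L_1} K$ is a coarse $D$-$Q_0$ bimodule. Hence $L^2Q_1$ is a coarse $D$-$L_2$ bimodule, and $L^2P \ominus L^2Q_1 = L^2Q_1 \otimes_{L_2} K'$ is a coarse $D$-$Q_1$ bimodule. So $D$ is coarse in $P$.

Each $S^{(i)}$ commutes with $S$, so $\pi(S^{(i)}) \subset Q^{\omega}$ by Lemma 4. A second application gives $\pi(L_i) \subset Q^{\omega}$. These algebras generate $\pi(P)$, because $d_r = (d_rx_r)x_r^*$.
\end{proof}

To choose $S$ and $D$ we use two results on synchronous games, stated in terms of traces as in \cite{PSSTW}. In each, the game is computed from a Turing machine $e$.
\begin{itemize}
\item From \cite{JNVWY} (see also \cite{GH}), there is a game $G^*_e$ which has a perfect strategy in a matrix algebra if $e$ halts, and has $\val(G^*_e,\C) \le \frac12$ otherwise.
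\item From \cite{Li} (see also \cite{AM}), there is a game $G^{co}_e$ which has a perfect strategy in some tracial algebra if $e$ does not halt. If $e$ halts, every strategy has score at most $\frac12$.
\end{itemize}

We view traces on a countable free group as points of a countable product of closed discs. A subset of such a product is \emph{effectively closed} if its complement is the union of a computably enumerable family of basic rational open sets. By compactness, coordinate projections of such sets are effectively closed. Also, given the enumeration, a search will terminate exactly when the set is empty. The traces on a finitely presented group form an effectively closed set. We write $S_{\sigma}$ for the GNS von Neumann algebra of a trace $\sigma$.

\begin{lem}
There is a finitely presented property (T) group $\Gamma$, and for each game $G$ a set $\mathcal{S}(G)$ of traces on $\Gamma$, with the following properties. The set $\mathcal{S}(G)$ is effectively closed, uniformly in $G$. It is nonempty if $G$ has a perfect strategy. For $\sigma \in \mathcal{S}(G)$, the algebra $S_{\sigma}$ contains a perfect strategy for $G$.
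\end{lem}
\begin{proof}
From \cite{CIOS}, there is a property (T) group $\Lambda$ with an exact sequence
$$1 \to \bigoplus_{c \in \Lambda_0} F_c \to \Lambda \stackrel{\epsilon}{\to} \Lambda_0 \to 1,$$
where $F_c \cong \mathbb{F}_3$ and $gF_cg^{-1} = F_{\epsilon(g)c}$. As in \cite{CDI}, every trace on $F_1$ extends to $\Lambda$. Indeed the normalizer of $F_1$ acts on it by inner automorphisms. So we may transport the trace to each $F_c$, take the product, and extend by zero.

From \cite{Sh}, $\Lambda$ is a quotient of a finitely presented property (T) group $\Gamma$. Fix lifts $\gamma_1,\gamma_2,\gamma_3 \in \Gamma$ of the generators of $F_1$.

Let a strategy for $G$ consist of $m$ projections. Put $q=(1+\gamma_2)/2$, and for $0 \le i<m$ define
$$y_i = \sum_{j=0}^{m-1} \gamma_1^j\,q\,\gamma_1^{-i}\,\frac{1+\gamma_3}{2}\,\gamma_1^{i}\,q\,\gamma_1^{-j} \in \mathbb{Q}[\Gamma].$$
Let $\mathcal{S}(G)$ consist of the traces for which the $y_i$ form a perfect strategy. This is a finite list of conditions $\sigma(r^*r)=0$.

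Suppose $(e_i)$ is a perfect strategy in an algebra $A$. In $M_m(A)$, let $\gamma_1$ be the cyclic shift, $q$ the first diagonal matrix unit, and $\gamma_3 = {\rm diag}(2e_i-1)$. Then $y_i = e_i \otimes 1$. Extending this trace from $F_1$ gives an element of $\mathcal{S}(G)$.
\end{proof}

For a trace $\beta$ on $\mathbb{F}_{\infty}$, let $B_{\beta}$ be the $II_1$ factor $S_{\beta} * L(\mathbb{F}_2)$. For a trace $\sigma$ on $\Gamma$, let $P_{\sigma,\beta} = P(S_{\sigma},B_{\beta}*B_{\beta})$, formed with the canonical generators.

The first half of the next proof adapts the Rosser-Mostowski construction of independent sentences \cite{Mo}. The second half follows an argument of \cite{GH}.

\begin{lem}
There are traces $\beta,\sigma_1,\sigma_2,\sigma_3$ and games $G_1,G_2,G_3$ such that $B_{\beta}$ is large, $\sigma_i \in \mathcal{S}(G_i)$, and $\val(G_j,P_{\sigma_i,\beta}) \le \frac12$ for $j \neq i$.
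\end{lem}
\begin{proof}
We first check that $\mathcal{L}(G) = \{(\sigma,\beta) : \val(G,P_{\sigma,\beta}) \le \frac12\}$ is effectively closed, uniformly in $G$. Each $L_i$ is a free factor of $Q_0$. So the expectations onto $L_i$, and then the trace of $P=P_{\sigma,\beta}$, are computed on words by centering and expanding. Every moment of the generators of $P$ is thus a computable polynomial in the values of $\sigma$ and $\beta$.

A strategy in an amplification of $P$ may be repeated so as to fill all but a small corner of some $M_n(P)$. Since $P$ is a factor, for large $n$ each partition of unity there is close in $2$-norm to a unitary conjugate of a diagonal one from $M_n(\C)$. We may take the unitary to be $\exp(ih)$, with $h$ a self-adjoint matrix of $^*$-polynomials over $\mathbb{Q}(i)$. So $\val(G,P)$ is the supremum of a computable sequence of computable functions of $(\sigma,\beta)$, as required.

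Let $\beta_1,\beta_2,\dots$ list the traces on $\mathbb{F}_{\infty}$ given by unitary matrices over $\mathbb{Q}(i)$, with almost all generators sent to $1$. For machines $e_1,e_2,e_3$, put $G_i = G^{co}_{e_i}$ and
$$Z_i = \{\sigma \in \mathcal{S}(G_i) : (\sigma,\beta_r) \in \mathcal{L}(G_j) \mbox{ for all } r \mbox{ and all } j \neq i\}.$$
By the recursion theorem we may choose the machines to behave as follows. All three run the same search for an index $i$ with $Z_i$ empty. If the search returns $i$, then $e_i$ runs forever and the other two halt.

If the search did return $i$, then $\mathcal{S}(G_i)$ would be nonempty and the other conditions defining $Z_i$ would be automatic. This is absurd. So it never returns, and every $Z_i$ is nonempty.

Let $\mathcal{B}$ be the set of $\beta$ for which there are $\sigma_i \in \mathcal{S}(G_i)$ with $(\sigma_i,\beta) \in \mathcal{L}(G_j)$ for all $j \neq i$. It is effectively closed. It contains every $\beta_r$, and hence every trace coming from a matrix algebra.

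For a machine $e$, let $\mathcal{B}_e$ consist of those $\beta \in \mathcal{B}$ for which the first generators are the symmetries $2e^x_a-1$ of a perfect strategy for $G^*_e$. The set of $e$ with $\mathcal{B}_e$ empty is computably enumerable, and contains no halting machine. It therefore misses some nonhalting machine $e$. Any $\beta \in \mathcal{B}_e$ has $B_{\beta}$ large.
\end{proof}

\subsection{The triangle of commuting squares}

Fix the data of Lemma 9, and read indices modulo $3$. Let $A_1,A_2,A_3$ be copies of $B_{\beta}$, and put
$$N_0 = A_1*A_2*A_3, \qquad D_i = A_i*A_{i+1}, \qquad S_i = S_{\sigma_i}, \qquad P_i = P(S_i,D_i).$$
Define $N_r = N_{r-1} *_{D_r} P_r$ for $r=1,2,3$, and let $M=N_3$. The order in which the $P_r$ are attached does not matter.

By Lemmas 1 and 7, $D_r$ is coarse in $N_{r-1}$ and in $P_r$. All of $A_i$, $P_i$ and $N_r$ are coarse $II_1$ subfactors of $M$.

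Since $N_0 = D_1 *_{A_2} D_2$, we have $N_2 = P_1 *_{A_2} P_2$. By symmetry there are three commuting squares
$$\begin{array}{ccc}P_{i-1}&\subset&M\\ \cup& &\cup\\ A_i&\subset&P_i\end{array}$$
By Lemma 1, there is a decomposition of $P_{i-1}$-$P_i$ bimodules
\begin{equation}\label{edge}
L^2M = (L^2P_{i-1} \otimes_{A_i} L^2P_i) \oplus \mbox{(coarse)}.
\end{equation}

Conjugating $A_j$ by powers of a Haar unitary of $A_{j+1}$ embeds $N_0$ in $D_j \subset P_j$. Taking $j \neq i$, we see that $\val(G_i,N_0) \le \frac12$. In particular each $S_i$ is large.

\begin{lem}
For $x_i \in M_n(P_i)$, let $Y_i : L^2(A_{i+1})^n \to L^2(A_i)^n$ be the compression of left multiplication by $x_i$. Write $\Tr$ for the usual trace of operators, and $\tau_n$ for the trace on $M_n(M)$ with $\tau_n(1)=n$. Then
$$\Tr(Y_i^*Y_i) \le \tau_n(x_i^*x_i), \qquad \Tr(Y_1Y_2Y_3) = \tau_n(x_1x_2x_3).$$
\end{lem}
\begin{proof}
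Summing over matrix entries reduces this to $n=1$. For $a \in A_i$ and $b \in A_{i+1}$ we have $\ip{Y_ib}{a} = \ip{x_i}{ab^*}$. The map $a \otimes b \mapsto ab$ is isometric. So $Y_i$ depends only on the projection $x_i^{\circ}$ of $x_i$ onto the closed span of $A_iA_{i+1}$, and its Hilbert-Schmidt norm is $\|x_i^{\circ}\|_2$. This gives the inequality.

Since $E_{N_2}(x_3) = E_{D_3}(x_3)$, replacing $x_3$ by $E_{D_3}(x_3)$ changes neither side of the identity. The same is true for the other indices. By density we may then take each $x_i$ to be a finite sum of reduced words in $D_i$.

Now $x_1x_2$ is a sum of reduced words in which no letter of $A_3$ precedes a letter of $A_1$. Among the words of $x_3^* \in A_1*A_3$, only those in $A_1A_3$ can pair with these. So we may replace $x_3$ by $x_3^{\circ}$, and likewise $x_1$ and $x_2$. Finally, if $x_i=a_ib_i$ with $a_i \in A_i$ and $b_i \in A_{i+1}$, both sides equal $\tau(b_3a_1)\tau(b_1a_2)\tau(b_2a_3)$.
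\end{proof}

We can now place each vertex and each edge of the triangle, and obtain our main result.

\begin{thm}
The separable $II_1$ factor $M$ embeds in $(M^t)^{\omega}$ if and only if $t$ is a positive integer.
\end{thm}
\begin{proof}
Clearly $M$ embeds in $M_n(M)$. Conversely, let $\pi: M \to pM_n(M)^{\omega}p$ be an embedding, with $\tau_n(p)=t$. We apply the preceding results to $n \times n$ matrices over all our algebras, and write $\widetilde{Q}$ for $M_n(Q)^{\omega}$.

Let $r \le p$ be a nonzero projection commuting with $\pi(S_i)$. The algebra $\pi(S_i)r$ is large, and is generated by a representation of $\Gamma$. Apply Theorem 2 to $N_3$, and then if necessary to $N_2$ and $N_1$. Composing the partial isometries, we carry $\pi(S_i)r$ into $\widetilde{N_0}$ or into some $\widetilde{P_j}$.

This algebra contains a perfect strategy for $G_i$, which rules out $N_0$ and every $j \neq i$. By Lemma 5, a full partial isometry $u_i$ carries $\pi(S_i)$ into $\widetilde{P_i}$. By Lemma 7,
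$$u_i^*\pi(P_i)u_i \subset \widetilde{P_i}.$$

Next let $r \le p$ be a nonzero projection commuting with $\pi(A_i)$. Consider
$$\xi = ru_{i-1} \otimes u_{i-1}^*u_i,$$
where the tensor product is taken coordinatewise over $M_n(P_{i-1})$. This sequence is left bounded, with $\|\xi\|^2 = \tau(r)$. Since $A_i \subset P_{i-1} \cap P_i$, we have $\pi(x)\xi = \xi\,u_i^*\pi(x)u_i$ for $x \in A_i$.

By (\ref{edge}), the $M$-$P_i$ bimodule $L^2M \otimes_{P_{i-1}} L^2M$ embeds in some $L^2M \otimes_{A_i} K$. So $\pi(A_i)r$ approaches $M_n(A_i)$, by Lemma 2. As $A_i$ is large, Lemma 5 gives a full partial isometry $v_i$ carrying $\pi(A_i)$ into $\widetilde{A_i}$.

Each of $u_i^*v_i$ and $u_i^*v_{i+1}$ intertwines two large subalgebras of $\widetilde{P_i}$. By Lemma 4 they lie in $\widetilde{P_i}$, and so does $x_i = v_i^*v_{i+1}$. Because $v_iv_i^*=p$, we have
$$\tau_n(x_i^*x_i) = \tau_n(x_1x_2x_3) = t.$$

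Lift $x_i$ to contractions in $M_n(P_i)$, and let $Y_{i,k}$ be the contractions given by Lemma 10. Then
$$\lim \Tr|Y_{i,k}|^3 \le \lim \Tr|Y_{i,k}|^2 \le t, \qquad \lim \Tr(Y_{1,k}Y_{2,k}Y_{3,k}) = t.$$
H\"older's inequality forces $\lim \Tr|Y_{1,k}|^3 = \lim \Tr|Y_{1,k}|^2 = t$.

For $0 \le s \le 1$, the distance from $s^2$ to $\{0,1\}$ is at most $4(s^2-s^3)$. Summing over singular values, the distance from $\Tr|Y_{1,k}|^2$ to the integers goes to zero. Hence $t$ is an integer.
\end{proof}

\begin{cor}
$M \otimes M_2(\C)$ does not embed in $M^{\omega}$, and every embedding of $M$ in $M^{\omega}$ has trivial relative commutant. The factors $M^t$, $t>0$, have pairwise distinct universal theories. No $II_1$ factor with property Gamma has the same universal theory as $M$.
\end{cor}
\begin{proof}
A projection of trace $0<t<1$ in the relative commutant would embed $M$ in $(M^t)^{\omega}$. This gives the first sentence. Amplifying Theorem 3 shows that $M^s$ embeds in $(M^t)^{\omega}$ only when $t/s$ is an integer, which gives the second.

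Suppose $N$ has property Gamma and the same universal theory as $M$. Then $M$ embeds in $N^{\omega}$, and by a diagonal argument it commutes there with a projection of trace $\frac12$. The separable algebra they generate embeds in $M^{\omega}$, contradicting the first sentence.
\end{proof}

\end{document}
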